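\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Rm}{\operatorname{Rm}}

\begin{document}

\title[Partial data inverse problems for the $p$--Laplacian]{Partial data inverse problems for the $p$--Laplacian on Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth compact Riemannian manifold of dimension $n\ge3$ and a positive potential on it are determined by the Dirichlet--to--Neumann map of $-\Delta_pu+V|u|^{p-2}u=0$ on an arbitrary open subset of the boundary, when $p>3/2$, $p\ne2$. Nothing is assumed about the geometry or about the critical points of solutions. The proof rests on a local uniqueness theorem for Green kernels, which applies to incomplete manifolds.
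\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n\ge3$ with boundary. The recent work \cite{O} shows that the Dirichlet--to--Neumann map of the Laplacian, on any open subset of $\p M$, determines $g$ up to an isometry. For equations with gradient nonlinearities, partial data problems have been solved by linearizing repeatedly at the zero solution, see \cite{KU}. This requires an elliptic linear part, which the $p$--Laplacian does not have. One has to linearize at a nonzero solution instead. The resulting operator degenerates on the critical set of that solution, and this set is unknown.

We first prove a local version of the linear uniqueness theorem which is insensitive to such degenerations. We then use it to solve an anisotropic inverse problem for the $p$--Laplacian.

By a \emph{Green kernel} of a metric $g$ on an open set $U$ we mean a symmetric kernel $G$ on $U\times U$ such that $-\Delta_gG(\cdot,y)=\delta_y$. No boundary condition is imposed.

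\begin{thm}\label{thm_local}
Let $g_1,g_2$ be smooth metrics near $0\in\R^n$, $n\ge3$, with Green kernels $G_1,G_2$. Let $W$ be one side of a smooth hypersurface through $0$. If $g_1=g_2$ on $W$ and $G_1=G_2$ on $W\times W$, then near $0$ there is an isometry between $g_1$ and $g_2$ which is the identity on $W$.
\end{thm}

We now turn to the nonlinear problem. Let $1<p<\infty$, let $0\le V\in C^\infty(M)$, and let $\Gamma\subset\p M$ be open and non-empty. For real $f\in C_0^\infty(\Gamma)$, the problem
\begin{equation}\label{eq_main}
\begin{cases}-\dv_g(|\nabla u|_g^{p-2}\nabla u)+V|u|^{p-2}u=0&\text{in } M,\\ u=f&\text{on }\p M,\end{cases}
\end{equation}
has a unique weak solution $u_f\in C^{1,\alpha}(M)$, see Appendix \ref{app}. The partial Dirichlet--to--Neumann map is the density
\[
\Lambda^\Gamma_{g,V}f=|\nabla u_f|_g^{p-2}\p_\nu u_f\,dS_g|_\Gamma .
\]
Below, $(M_j,g_j)$, $j=1,2$, are two manifolds as above whose boundaries share the open set $\Gamma$. Our main result is the following.

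\begin{thm}\label{thm_main}
Let $n\ge3$, $p>3/2$, $p\neq2$, and let $0<V_j\in C^\infty(M_j)$. Assume that $\Lambda^\Gamma_{g_1,V_1}=\Lambda^\Gamma_{g_2,V_2}$. Then there is a diffeomorphism $\Phi:M_1\to M_2$ such that $\Phi|_\Gamma=\mathrm{Id}$ and
\[
\Phi^*g_2=g_1,\quad V_2\circ\Phi=V_1\quad\text{if }p\ne n,\qquad \Phi^*(V_2^{2/n}g_2)=V_1^{2/n}g_1\quad\text{if }p=n.
\]
\end{thm}

\begin{rem}
The conclusion cannot be improved. When $p=n$, the pairs $(g,V)$ and $(c^2g,c^{-n}V)$ have the same data. When $p=2$ the theorem is false: if $c>0$ equals $1$ near $\p M$, then $(g,V)$ and $(c^{4/(n-2)}g,\,c^{-4/(n-2)}(V-\Delta_gc/c))$ have the same data. Thus the nonlinearity removes a gauge of the linear problem.
\end{rem}

\begin{rem}
Let $p\ne n$. On a Euclidean domain, the operator $\dv(\gamma|\nabla u|^{p-2}\nabla u)$ corresponds to the metric $\gamma^{2/(n-p)}dx^2$. By Liouville's theorem on conformal maps, Theorem \ref{thm_main} therefore determines both a weight $\gamma$ and a positive potential, with no gauge.
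\end{rem}

The next result allows $V=0$ and all exponents $p\neq 2$. Call $f\in C_0^\infty(\Gamma)$ a \emph{bump} if $f\ge0$, the set $\{f>0\}$ is a small coordinate disc, and the only critical point of $f$ in this disc is a maximum.

\begin{thm}\label{thm_reg}
Let $n\ge3$, $1<p<\infty$, $p\ne2$, and $0\le V_j\in C^\infty(M_j)$. If $p=n$, assume that $V_j=1$. Suppose that $\Lambda^\Gamma_{g_1,V_1}=\Lambda^\Gamma_{g_2,V_2}$. Let $u_j$ be the solutions corresponding to a bump $f$, and let $N_j$ be the set of interior points where $\nabla u_j\ne0$.
\begin{itemize}
\item[(i)] There is an isometry $\Phi:(N_1,g_1)\to(N_2,g_2)$ such that $u_2\circ\Phi=u_1$ and $V_2\circ\Phi=V_1$.
\item[(ii)] If $|\nabla u_j|^{-|p-2|}\in L^1(M_j)$, $j=1,2$, then $\Phi$ extends to an isometry $M_1\to M_2$ which is the identity on $\Gamma$.
\end{itemize}
\end{thm}

\begin{rem}
Two cases are not fully settled here. If $V_j>0$ and $p\le3/2$, we recover the manifold only off a closed set of measure zero. If $V_j=0$, we recover $N_j$, but we do not prove that it is dense. Any uniqueness proof for $V=0$ must exclude a ball on which all solutions are constant, since the metric in such a ball does not affect the data.
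\end{rem}

Let us review earlier work. The inverse problem for the weighted $p$--Laplacian was introduced in \cite{SZ}, where the weight is determined at the boundary. Monotonicity methods are developed in \cite{BHKS}, \cite{GKS}. Linearization at a solution without critical points is used in \cite{CF} to prove uniqueness in the plane, and for a class of analytic weights when $n\ge3$. See also \cite{LL}, and \cite{CG} for equations with absorption. Uniqueness for smooth weights on Euclidean domains, $n\ge3$, with full data, is obtained in \cite{P}. To our knowledge, Theorem \ref{thm_main} is the first result in which an arbitrary smooth metric in dimension $n\ge 3$ is recovered for the $p$--Laplacian, and it is new even when $\Gamma=\p M$.

When the $G_j$ are Dirichlet Green functions of compact manifolds, Theorem \ref{thm_local} is essentially the local extension theorem of \cite{O}. The mixed Green kernel, the use of harmonic coordinates, and the transfer of harmonic functions on shrinking balls all appear there; see also \cite{CJLT}. Our kernels do not come from compact manifolds, so we give a complete proof and use no result of \cite{O}. Its quantitative part is based on an energy identity of Mukhometov type \cite{Mu} in a negatively curved conformal metric, and on the finite type property of conformal Killing tensors. The identification of points by values of solutions goes back to \cite{LaU}, \cite{LLS}.

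We now outline the proof of Theorem \ref{thm_reg}. The data determine the linearized boundary map, even though critical points are present. The linearized equation is the Laplace equation of an incomplete metric $\g_j$ on $N_j$, and Theorem \ref{thm_local} continues an isometry between $\g_1$ and $\g_2$ away from $\Gamma$. Varying $f$, we show that this isometry also preserves $u_j$ and $g_j$. It therefore preserves $|\nabla u_j|$, so that it cannot reach one critical set before the other. Finally, the linearized Green kernels tell how $N_j$ is glued across the critical set.

Theorem \ref{thm_local} is proved in Section \ref{sec_local}, and Theorem \ref{thm_reg} (i) in Section \ref{sec_reg}. Section \ref{sec_main} contains the proofs of Theorem \ref{thm_reg} (ii) and Theorem \ref{thm_main}. Appendix \ref{app} treats the critical set and the linearization.

\section{Proof of Theorem \ref{thm_local}}\label{sec_local}

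We may assume that $g_1(0)$ is Euclidean, and that $W$ lies below a hypersurface tangent to $\{x_n=0\}$. Working \emph{at scale} $s$ means using the coordinates $x/s$, the metrics $s^{-2}g_j$ and the kernels $s^{n-2}G_j$. As $s\to0$, the metrics tend to the Euclidean one in $C^\infty$ on bounded sets, $W$ tends to $\{x_n<0\}$, and the kernels stay bounded away from the diagonal. Constants below are independent of small $s$.

A function $\varphi$ is a \emph{Carleman weight} on a compact set if $\nabla\varphi\ne0$ and
\[
\Hess\varphi(\nu,\nu)+\Hess\varphi(\xi,\xi)>0
\]
there, for $\nu=\nabla\varphi/|\nabla\varphi|$ and all unit $\xi\perp\nu$. This condition is conformally invariant. It implies the estimate
\[
k^{3/2}\|e^{k\varphi}u\|_{L^2}+k^{1/2}\|e^{k\varphi}\nabla u\|_{L^2}\le C\|e^{k\varphi}\Delta u\|_{L^2}
\]
for large $k$ and $u$ supported in the set, uniformly under small perturbations of the metric \cite[Theorem 8.3.1]{H}. Cutoffs, local elliptic estimates and duality give two consequences.
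\begin{itemize}
\item[(C1)] If $e^{k\varphi}|\Delta u|\le1$ on the compact set $Y$ and $e^{k\varphi}|u|\le1$ near $\p Y$, then $e^{k\varphi}|u|\le Ck^C$ on compact subsets of the interior of $Y$.
\item[(C2)] The equation $\Delta z=F$ has a solution with $\|e^{-k\varphi}z\|_{L^2}\le C\|e^{-k\varphi}F\|_{L^2}$.
\end{itemize}
We also use unique continuation, H\"older propagation of smallness \cite{ARRV}, and the Lax--Malgrange form of Runge's theorem \cite{Lax}.

\subsection{Transfer of harmonic functions}

\begin{lem}\label{lem_T}
There is $c>0$ with the following property at all small scales. If $u$ is $g_1$--harmonic in $B(0,1)$ and $|u|\le1$, then there is a unique $g_2$--harmonic function $Tu$ in $B(0,c)$ which equals $u$ on $W$. Moreover $|Tu|\le C$.
\end{lem}

\begin{proof}
We use the duality argument of \cite{RS}. Fix a ball $B_0\Subset W\cap\{2<|x|<3\}$, and let $\kappa\in L^2(B(0,1/2))$. By Green's formula, $\int\kappa u$ is bounded by the $H^1$ norm of $G_1\kappa$ on $\{2/3<|x|<5/6\}$. Propagation of smallness from $B_0$ gives, for all $k\ge1$,
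\[
\Big|\int\kappa u\Big|\le Ce^{Ck}\|G_1\kappa\|_{L^2(B_0)}+e^{-k}\|\kappa\|_{L^2}.
\]
By the Hahn--Banach theorem there are $F_k\in L^2(B_0)$ with $\|F_k\|\le Ce^{Ck}$ and $\|u-G_1F_k\|_{L^2(B(0,1/2))}\le e^{-k}$. The function $d_k=G_2(F_{k+1}-F_k)$ is $g_2$--harmonic and $O(e^{Ck})$ in $B(0,1/3)$. It is $O(e^{-k})$ on $W\cap B(0,1/3)$, since $G_1=G_2$ on $W\times W$.

Let $a=-e_n/10$ and $\rho_0=1/10-c$. Apply (C1) on $\{\rho_0\le|y-a|\le1/5\}$, with the weight $\lambda(|y-a|^{-1}-\rho_0^{-1})$. Taking first $\lambda$ large and then $c$ small, we get $|d_k|\le Ck^Ce^{-k/2}$ in $B(0,c)$. Thus $Tu=\lim G_2F_k$ exists. Uniqueness follows from unique continuation.
\end{proof}

Let $X$ be $g_1$--harmonic coordinates with $X(0)=0$, $dX(0)=I$. Then $TX$ is a $g_2$--harmonic chart, equal to $X$ on $W$. We use the chart $X$ for $(g_1,G_1)$ and the chart $TX$ for $(g_2,G_2)$. The hypotheses are preserved, and we must show that $g_1=g_2$ near $0$.

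The Laplacians are now positive multiples of operators $P_j=\sum a_j^{lm}\p_l\p_m$ with $a_j^{nn}=1$. The matrix $b=a_2-a_1$ vanishes on $W$. Let $\mathcal S$ be the space of $g_1$--harmonic functions in a fixed small ball $U$ centered at $0$. For $u\in\mathcal S$, the function $Su=Tu-u$ is defined in a fixed neighborhood of $0$, and
\begin{equation}\label{eq_S}
P_2Su=(P_1-P_2)u,\qquad Su|_W=0,\qquad S1=Sx_l=0.
\end{equation}

Write $S_yu=Su(y)$. We say that $S_y$ is \emph{carried} by a compact set $Z$ with norm $M$ if $|S_yu|\le M\sup_Z|u|$ for all $u\in\mathcal S$. If $Z$ is star-shaped in some chart, Runge's theorem extends $S_y$ to functions harmonic near $Z$. Then $K_y(x)=S_yG_1(x,\cdot)$ is harmonic in $U\setminus Z$, and
\begin{equation}\label{eq_rep}
S_yu=-\int K_y\,\Delta_{g_1}(\chi u)\,dV_{g_1}
\end{equation}
for $\chi\in C_0^\infty(U)$ equal to $1$ near $Z$. If $K_y$ continues harmonically to the complement of a smaller compact set, then \eqref{eq_rep} remains true when $\chi=1$ only near that set.

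\begin{lem}\label{lem_int}
Let $Z_1,\dots,Z_m$ be star-shaped about the same point in the same chart. If each of them carries $S_y$ with norm $M$, then any compact neighborhood of $\bigcap Z_i$ carries $S_y$ with norm $CM$.
\end{lem}

\begin{proof}
The sets $U\setminus(Z_i\cup Z_l)$ are connected, so the functions $K_y$ defined outside the various $Z_i$ agree on overlaps. Now use \eqref{eq_rep}.
\end{proof}

\subsection{Shrinking the carriers}

\begin{lem}\label{lem_step}
Let $Y\subset Z\subset\operatorname{int}Z'$ be compact sets, with $Z$ star-shaped. Let $\psi$ be a Carleman weight for $g_1$ on $Z'$, let $\varphi$ be one for $g_2$ on $Y$, and let $\psi+\varphi\le0$ on $Y$. Suppose that $Z$ carries $S_y$ with norm $M$ for all $y\in Y$. For $y$ near $\p Y$, suppose that either $S_y=0$, or $S_y$ is carried with norm $M$ by a subset of $Z$ on which $\psi\le-\varphi(y)$.

If $y\in\operatorname{int}Y$ and $t>-\varphi(y)$, then $Z'\cap\{\psi\le t\}$ carries $S_y$ with norm $C(M+\|b\|_{L^\infty(Y)})$, locally uniformly in $y$.
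\end{lem}

\begin{proof}
Put $M'=M+\|b\|_{L^\infty(Y)}$. If $v$ is harmonic near $Z$ and $|v|+|\nabla^2v|\le e^{k\psi}$ on $Z$, then \eqref{eq_S} and (C1) give
\begin{equation}\label{eq_wt}
|S_yv|\le CM'k^Ce^{-k\varphi(y)}.
\end{equation}
Choose $-\varphi(y)<t'<t''<t$, and a cutoff $\chi$ equal to $1$ for $\psi\le t'$ and to $0$ for $\psi\ge t''$. Let $u\in\mathcal S$ satisfy $|u|\le1$ on $Z'\cap\{\psi\le t\}$. By (C2) and elliptic estimates, we can solve $P_1z_k=P_1(\chi u)$ near $Z$ with
\[
|z_k|+|\nabla^2z_k|\le Ck^Ce^{k(\psi-t')}\quad\text{on }Z.
\]
The functions $u_k=\chi u-z_k$ are harmonic near $Z$. The differences $u_{k+1}-u_k$ obey the same bound as $z_k$. So does $u-u_k$, with a constant depending on $u$. By \eqref{eq_wt}, $S_yu_k\to S_yu$ and $\sum_k|S_y(u_{k+1}-u_k)|\le CM'$. The first term of the sequence $S_yu_k$ is bounded by $CM$.
\end{proof}

At scale $s$, let $\rho(y)=|y+e_n|-1$ and $D_c=\{\rho\le c\}$, $0\le c\le1/2$. We consider the property
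\[
\cP(r,c):\quad\text{for all }y\in D_c,\ \text{the ball }\overline{B(y,r)}\text{ carries }S_y\text{ with norm }1.
\]
Since $D_0\subset\overline W$ for small $s$, the property $\cP(r,0)$ holds for all $r>0$.

\begin{lem}\label{lem_start}
For each $r>0$, $\cP(r,1/2)$ holds at all sufficiently small scales.
\end{lem}

\begin{proof}
Fix $R\ge1$ and $\eta>0$. By Lemma \ref{lem_T}, the ball $\overline{B(0,2R/c)}$ carries $S_y$ for $|y|\le2R$. For $x\in W$ outside this ball, unique continuation in $y$ gives $K_y(x)=G_2(x,y)-G_1(x,y)$. This formula continues $K_y$ to $\{x_n<-\eta/2\}$ when $y\notin W$. By \eqref{eq_rep}, the set
\[
Z=\{|x|\le3R/c,\ x_n\ge-\eta\}
\]
carries $S_y$ with bounded norm for $|y|\le2R$. Since $b\to0$ as $s\to0$, \eqref{eq_S} and propagation of smallness show that this norm is $o(1)$ for $|y|\le R$.

Let $y_0\in D_{1/2}$ lie in $\{x_n\ge0\}$, and let $B\ni y_0$ be an open ball which meets $\{x_n<0\}$. Let $a$ be the lowest point of $\overline B$, and take $\eta=-a_n/4$. In the coordinates $x^*=(x-a)/|x-a|^2$ we have $B=\{x_n^*>t_0\}$ with $t_0>0$. On $\{x_n\ge-2\eta\}$ we have $x_n^*>0$ and $2|x^*|^2\le C_1$ for some $C_1$. Put
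\[
\psi=-x_n^*+\varepsilon|x^*|^2,\qquad \varphi=x_n^*+\varepsilon|x^*|^2-C_1\varepsilon ,
\]
with $\varepsilon$ so small that $\varphi(y_0)>t_0$ and neither function has a critical point in this half-space. Both are strictly convex in $x^*$. Hence they are Carleman weights on any fixed compact subset of it, for small $s$.

We have $\psi+\varphi\le0$ and $\psi\le C_1\varepsilon/2$. If $R$ is large, then $\varphi\le-C_1\varepsilon/2$ near $|y|=R$. Lemma \ref{lem_step} applies with $Y=\{|y|\le R,\ y_n\ge-\eta\}$ and $t=-t_0$. It shows that $\overline B$ carries $S_y$ with norm $o(1)$, for $y$ in a neighborhood of $y_0$ independent of $s$.

The closures of all such balls $B$ intersect in $\{y_0\}$. Finitely many of them therefore intersect inside $B(y_0,r/4)$. Lemma \ref{lem_int} and compactness complete the proof, since $S_y=0$ on $W$.
\end{proof}

\subsection{Small carriers force the metrics to be close}

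Fix a large integer $k$. Call a multi-index $\alpha$ \emph{reduced} if $\alpha_n\le1$. The jet of a solution of $P_1v=0$ is determined by its reduced derivatives, and these can be prescribed at a point up to any finite order. For reduced $\alpha$ with $|\alpha|\le k+2$, choose $v_\alpha\in\mathcal S$ such that $\p^\beta v_\alpha(0)=\delta_{\alpha\beta}$ for reduced $\beta$, $|\beta|\le k+2$. For $|\alpha|\le1$ take $v_\alpha=x^\alpha$.

At scale $s$, replace $v_\alpha$ by $s^{-|\alpha|}v_\alpha(sx)$. These functions tend to harmonic polynomials as $s\to0$. Hence for $y\in D_{1/2}$ and $|\alpha|\le k$ there is a unique combination $v_{\alpha,y}$ of the $v_\beta$, $|\beta|\le k$, whose reduced derivatives at $y$ of order at most $k$ are $\delta_{\alpha\beta}$. It vanishes to order $|\alpha|$ at $y$. Set
\[
\mu_\alpha(y)=S_yv_{\alpha,y}.
\]
By \eqref{eq_S}, $\mu_\alpha=0$ when $|\alpha|\le1$. The functions $b$ and $Sv_\beta$ vanish to infinite order at $0$. Therefore $b$ and $\mu_\alpha$ tend to $0$ in every $C^m(D_{1/2})$ as $s\to0$.

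\begin{lem}\label{lem_mom}
If $s$ is small, depending on $k$, and $0<r<1$, then $\cP(r,c)$ implies
\[
\|b\|_{C^2(D_c)}+\sum_\alpha\|\mu_\alpha\|_{C^2(D_c)}\le C_kr^{k/4}.
\]
\end{lem}

\begin{proof}
All norms are taken on $D_c$. Let $\mathcal D=\sum\mu_\alpha\p^\alpha$. If $v$ is one of the $v_\beta$, then $v-\sum\p^\alpha v(y)v_{\alpha,y}$ vanishes to order $k+1$ at $y$. Hence $Sv-\mathcal Dv=O(r^{k+1})$. By interpolation with the bounds in higher norms, this function is $O(r^{k/2})$ in any fixed $C^m$. Applying $P_2$, we get
\[
\big((P_2-P_1)+[P_1,\mathcal D]+(P_2-P_1)\mathcal D\big)v=O(r^{k/2}).
\]
Modulo left multiples of $P_1$, the operator on the left is a combination of reduced derivatives of order at most $k+2$. Letting $v$ run over the $v_\beta$, we see that its coefficients are $O(r^{k/2})$ in $C^m$.

Let $\mu^{(i)}(y,\xi)=\sum_{|\alpha|=i}\mu_\alpha(y)\xi^\alpha$, regarded as a polynomial in $\xi$ modulo $a_1\xi\cdot\xi$. The coefficients of order $i+1$ and of order $2$ give
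\begin{equation}\label{eq_tri}
X\mu^{(i)}=\sum_{l>i}L_{il}\mu^{(l)}+E_i\quad(2\le i\le k),\qquad b=\sum_lL_l\mu^{(l)}+E_1 .
\end{equation}
Here $X$ is the Poisson bracket with $a_1\xi\cdot\xi$, and the $L$'s are linear differential operators. Each $E_i$ is the sum of an $O(r^{k/2})$ term and of a bilinear differential expression in $b$ and $\mu$.

The operator $X$ is of finite type. Indeed, in the Euclidean case its symbol at $\eta$ is a nonzero multiple of multiplication by $\eta\cdot\xi$. This is injective for all $\eta\in\mathbb C^n\setminus0$, because $\xi\cdot\xi$ is irreducible when $n\ge3$. By the Nullstellensatz, there is $m$ such that all derivatives of $\mu^{(i)}$ of order $m$ are combinations of derivatives of $X\mu^{(i)}$ and of lower order derivatives of $\mu^{(i)}$, cf. \cite{Sm}. This persists for small $s$.

Since $\mu^{(i)}=0$ on $D_0$, integration along the radii of $D_c$ bounds $\mu^{(i)}$, in any $C^l$, by finitely many derivatives of $X\mu^{(i)}$. We apply this to \eqref{eq_tri} for $i=k,\dots,2$, and interpolate. For $x=\|b\|_{L^\infty}+\|\mu\|_{L^\infty}$ we obtain $x\le C_k(x^{4/3}+r^{k/2})$. As $x$ is small, $x\le C_kr^{k/2}$. One more interpolation gives the lemma.
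\end{proof}

\subsection{The main estimate}

\begin{prop}\label{prop_conc}
There are $\sigma,c_*,r_*>0$ such that the following holds at all small scales. Let $r\le r_*$, $0\le c'<c\le c_*$ and $c-c'\ge r^\sigma$. Then $\cP(r,c)$ and $\cP(r^{(1+\sigma)^2},c')$ imply $\cP(r^{1+\sigma},(c+c')/2)$.
\end{prop}

\begin{proof}
Constants $C$ in exponents depend only on $n$. We choose $\sigma$, $c_*$, the integer $k$ of Lemma \ref{lem_mom}, and $r_*$, in this order.

\emph{Step 1. A negatively curved metric.} Put $\delta=c-c'$, $\tau=(c-\rho)/\delta$, and
\[
h(\tau)=1-\sigma^3+2\sigma\tau+\frac{\sigma^2}2(\tau+\tau^2),\qquad \varrho=r^{h(\tau)},\qquad \hat g=\varrho^{-2}g_1,
\]
for $-1<\tau<2$. Let $\ell=\log\varrho$ and $L=\log(1/r)$. The $\hat g$--curvature of a plane $\pi$ is
\[
\varrho^2\big(\sec_{g_1}(\pi)+\operatorname{tr}_\pi\Hess\ell-|\nabla^{\perp\pi}\ell|^2\big).
\]
Since $h''=\sigma^2$ and $\sigma\le h'\le5\sigma$, the bracket is at most $C-L\sigma^2|\nabla\rho|^2\delta^{-2}+CL\sigma\delta^{-1}$. This is less than $-1$ if $c_*/\sigma$ is small.

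A function $u$ is $g_1$--harmonic if and only if $\varrho^{(n-2)/2}u$ is annihilated by $\Delta_{\hat g}+Q$, where $Q=\varrho^{(n+2)/2}\Delta_{g_1}\varrho^{(2-n)/2}$. With respect to $\hat g$ we have
\begin{equation}\label{eq_curv}
\sec\le-\kappa,\quad\kappa=r^{2+C\sigma},\qquad|\nabla^i\Rm|+|\nabla^iQ|\le r^{2+i-C\sigma},\quad i\le4.
\end{equation}
Let $d$ be the $\hat g$--distance, let $\hat B(y,t)$ denote closed $\hat g$--balls, and put $D=r^{-4\sigma}$. For $y$ in the shell $\mathcal Y=\{0\le\tau\le1+\sigma^2/8\}$, the ball $\hat B(y,10D)$ is nearly Euclidean, and $\varrho$ is nearly constant on it. By Lemma \ref{lem_mom} we may assume that $b=O(r^{40})$ in $C^2(\mathcal Y)$.

We have $h\le1-\sigma^3/2$ for $\tau\le\sigma^2/8$, and $h\le(1+\sigma)^2-\sigma^3/2$ on $\mathcal Y$. Hence the hypotheses give the following, with norm $1$:
\begin{equation}\label{eq_layers}
\begin{aligned}
&\hat B(y,D/4)\text{ carries }S_y\text{ for all }y\in\mathcal Y,\\
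&\hat B(y,1/4)\text{ carries }S_y\text{ for }y\in\mathcal Y\text{ with }\tau\le\sigma^2/8\text{ or }\tau\ge1.
\end{aligned}
\end{equation}

\emph{Step 2. Qualitative continuation.} Let $t_*$ be the infimum of those $t\ge1/2$ for which $\hat B(y,t)$ carries $S_y$ with a norm bounded on $\mathcal Y$. We claim that $t_*=1/2$. Suppose not. Fix $y_0$ with $\sigma^2/8\le\tau\le1$, and $x_0$ with $d(x_0,y_0)=t_*$.

Let $m$ be the midpoint of the geodesic $\gamma$ from $y_0$ to $x_0$. Let $\psi_0$ be the signed distance to $\exp_m(\dot\gamma^\perp)$, positive at $x_0$. It is smooth on $\hat B(y_0,2D)$. By the Riccati equation and \eqref{eq_curv}, its Hessian on $\dot\gamma^\perp$ is at least $\kappa/8$ at $x_0$, and at most $-\kappa/8$ at $y_0$. So $\psi_0$ is a Carleman weight for $g_1$ near $x_0$. Since $b$ is much smaller than $\kappa$, the function $-\psi_0$ is one for $g_2$ near $y_0$.

On $\hat B(y_0,t_*)$, the function $\psi_0$ attains its maximum $t_0=\psi_0(y_0)+t_*$ only at $x_0$. Put $Z'=\hat B(y_0,t_*+\eta)$ and $Z=\hat B(y_0,t_*+\eta/2)$. For small $\eta$, the set $Z'\cap\{\psi_0\ge t_0-2\eta\}$ is close to $x_0$. Choose $F$ convex and increasing, with $F(t)=t$ for $t\ge t_0-\eta$, and with $F''/F'$ large for $t\le t_0-2\eta$. Then $\psi=F(\psi_0)$ is a Carleman weight on $Z'$. Let
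\[
Y=\hat B(y_0,\eta'),\qquad\varphi=-\psi_0-t_*-\varepsilon d(\cdot,y_0)^2+\varepsilon',
\]
where $\eta'$ and $\varepsilon$ are small compared with $\eta$ and $\kappa$, and $\varepsilon'=\varepsilon\eta'^2/8$.

On $Y$ we have $\psi\le t_0-\eta$, so $\psi+\varphi\le0$. As $\psi_0$ is $1$--Lipschitz, $\psi\le-\varphi(y)$ on $\hat B(y,t_*+\varepsilon')$ when $d(y,y_0)\ge\eta'/2$. By Lemma \ref{lem_step}, the set $Z'\cap\{\psi\le t_0-\varepsilon'/2\}$ carries $S_y$, uniformly for $y$ near $y_0$. This set omits $x_0$, and it is star-shaped in normal coordinates at $y_0$.

Finitely many choices of $x_0$, together with Lemma \ref{lem_int}, lower the radius below $t_*$ near $y_0$. By compactness and \eqref{eq_layers}, this contradicts the definition of $t_*$.

\emph{Step 3. An energy identity.} By Step 2, the function
\[
K(x,y)=(\varrho(x)\varrho(y))^{(n-2)/2}\big(G_1(x,y)+K_y(x)\big)
\]
is smooth for $y\in\operatorname{int}\mathcal Y$ and $3/4<d(x,y)<2D$. It satisfies
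\[
(\Delta_x+Q(x))K=0,\qquad(\Delta_y+Q(y)+\mathcal R)K=0.
\]
Here and below all operations refer to $\hat g$. The second order operator $\mathcal R$ acts in $y$, and its coefficients are $O(r^{10})$ in $C^1$.

Let $\hat a$ be the principal part of $\Delta_y+\mathcal R$. On the product, define the contravariant tensor
\[
\Theta=\hat g_x^{-1}\oplus(-\beta\hat a),\qquad\beta=1/\hat a(\nabla_yd,\nabla_yd)=1+O(r^9).
\]
Then $\Theta(\nabla d,\nabla d)=0$ exactly. Let $N=\Theta\nabla d$ and
\[
J=(NK)\,\Theta\nabla K-\tfrac12\Theta(\nabla K,\nabla K)N .
\]
We have $J\cdot\nabla d=(NK)^2$. With $\xi=(\nabla_xK,-\nabla_yK)$, a direct computation gives
\begin{align*}
\dv J={}&\Hess d(\xi,\xi)+(Q(y)-Q(x))K\,NK\\
&-\tfrac12(\Delta_xd-\Delta_yd)\Theta(\nabla K,\nabla K)+O(r^8)(|\nabla K|^2+K^2).
\end{align*}
By the Riccati equation,
\[
\Delta_xd=\frac{n-1}d-\frac d3\operatorname{Ric}(\dot\gamma,\dot\gamma)+O(r^{3-C\sigma}),
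\]
and $\Delta_yd$ has the same expansion. Thus both $\Delta_xd-\Delta_yd$ and $Q(y)-Q(x)$ are $O(r^{3-C\sigma})$.

Let $\nabla^\perp K$ denote the components of $\nabla_xK$ and $\nabla_yK$ orthogonal to the geodesic $\gamma$ joining $y$ and $x$. The second variation formula and \eqref{eq_curv} give $\Hess d(\xi,\xi)\ge C^{-1}\kappa|\nabla^\perp K|^2$ for $d\ge1$.

Take a cutoff $\chi(\tau(y))$, supported in $\sigma^2/32<\tau<1+\sigma^2/8$ and equal to $1$ for $\sigma^2/8\le\tau\le1+\sigma^2/16$. Set
\[
I=\int_{1<d<D}\chi\,(|\nabla K|^2+K^2)<\infty .
\]
By \eqref{eq_layers} and elliptic estimates, $K$ and $\nabla K$ are $O(r^{-C})$ where $d=D$, and also where $d\ge1$ and $\nabla\chi\ne0$. Integrating $\dv(\chi J)$ over $\{t<d<D\}$, we obtain
\begin{equation}\label{eq_energy}
\int_{d=t}\chi(NK)^2+\kappa\int_{t<d<D}\chi|\nabla^\perp K|^2\le r^{-C}+r^{3-C\sigma}I,\qquad1\le t\le D.
\end{equation}

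It remains to bound $K$ and its radial derivative $K_t$ in $x$. For fixed $y$, let
\[
m(t)=\int_{d=t}|\nabla_x^\perp K|^2,\qquad e(t)=\int_{d=t}(K_t^2+t^{-2}K^2)-m(t).
\]
Rellich's identity for the equation in $x$ gives $|e'|\le Ct^{-1}(e+2m)$. By Gronwall's inequality, $e(t)\le CD^C(|e(D)|+\int_1^Dm)$. This bounds $K$ and $K_t$. The radial derivative in $y$ equals $K_t-NK+O(r^8|\nabla K|)$.

Combining these bounds with \eqref{eq_energy}, we get $I\le r^{-C}+r^{1-C\sigma}I$. We fix $\sigma$ so that $C\sigma<1/2$, and conclude that $I\le r^{-C}$.

\emph{Step 4. Removing the polynomial loss.} Let $1/2\le\tau(y)\le1$. By Step 3, elliptic estimates and \eqref{eq_rep}, the ball $\hat B(y,3)$ carries $S_y$ with norm $r^{-A}$, where $A=A(n)$. Since $h(1/2)=1+\sigma+3\sigma^2/8-\sigma^3$, this ball lies in $B(y,r^{1+\sigma+\sigma^2/4})$.

Choose $k_1$ with $k_1\sigma^2/4>A+1$, and take $k=8k_1+200$. Let $u\in\mathcal S$ satisfy $|u|\le1$ on $B(y,r^{1+\sigma})$. Write
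\[
u=\sum_{|\alpha|\le k_1}\p^\alpha u(y)v_{\alpha,y}+u'.
\]
By Lemma \ref{lem_mom}, $S_y$ applied to the sum is $O(r^{k/4-2k_1})$. The function $u'$ is bounded on $B(y,r^{1+\sigma})$ and vanishes to order $k_1+1$ at $y$. Hence $S_yu'=O(r^{k_1\sigma^2/4-A})$. So $|S_yu|\le1$ if $r_*$ is small. For $\tau(y)\ge1$, the required bound is part of the hypothesis.
\end{proof}

\subsection{End of the proof}
Let $r_i=r_0^{(1+\sigma)^i}$, where $r_0\le r_*$ is so small that $\sum r_i^\sigma<c_*/2$. Fix a scale at which Lemma \ref{lem_mom}, Proposition \ref{prop_conc} and $\cP(r_0,c_*)$ hold. This is possible by Lemma \ref{lem_start}. Let $c_i$ be the largest $c\in[0,c_*]$ for which $\cP(r_i,c)$ holds.

The sequence $c_i$ is non-increasing, so $\delta_i=c_i-c_{i+1}\to0$. By Proposition \ref{prop_conc}, for each $i$ either $c_i-c_{i+2}<r_i^\sigma$, or $\delta_i\le\delta_{i+1}$. Hence $\delta_i\le\max(r_i^\sigma,\delta_{i+1})$, and therefore $\delta_i\le r_i^\sigma$. It follows that $c_i\ge c_*/2$ for all $i$.

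Lemma \ref{lem_mom} now gives $b=0$ on $D_{c_*/2}$, which is a neighborhood of $0$. Thus $g_2$ is conformal to $g_1$ there. The coordinates are harmonic for both metrics and $n\ge3$, so the conformal factor is constant. It equals $1$ on $W$. This proves Theorem \ref{thm_local}. \qed

\section{Proof of Theorem \ref{thm_reg} (i)}\label{sec_reg}

\subsection{The linearized problem}
Let $\Gamma_+=\{f>0\}$. Dropping the index $j$, put
\begin{equation}\label{eq_A}
\begin{gathered}
A=|\nabla u|^{p-2}\Big(g^{-1}+(p-2)\frac{\nabla u\otimes\nabla u}{|\nabla u|^2}\Big),\\
Lv=-\dv(A\nabla v)+(p-1)Vu^{p-2}v.
\end{gathered}
\end{equation}
Appendix \ref{app} shows that $N$ is connected. It also provides a Hilbert space $\cH_0$ on which the quadratic form $q$ of $L$ is a norm, and a corresponding Green kernel $G$ of $L$ on $N$. For $h\in C_0^\infty(\Gamma)$, the derivative $v_h=\p_tu_{f+th}|_{t=0^+}$ exists in $C^\infty(N\cup\Gamma_+)$. By the hypothesis, $v_h^1$ and $v_h^2$ have the same values and the same fluxes on $\Gamma_+$.

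By homogeneity $Lu=0$, and hence $uL(u\phi)=-\dv(u^2A\nabla\phi)$. Define a metric $\g$ on $N\cup\Gamma_+$ by
\[
\g^{-1}dV_\g=u^2A\,dV_g .
\]
Then $\phi_h=v_h/u$ is $\g$--harmonic, and $\cG(x,y)=G(x,y)/(u(x)u(y))$ is a Green kernel of $\g$. The functions $\phi_h^1$, $\phi_h^2$ have the same values and fluxes on $\Gamma_+$. From now until Section \ref{sec_main} we take $h\in C_0^\infty(\Gamma_+)$. Then
\begin{equation}\label{eq_poisson}
\phi_h(y)=-\int_{\Gamma_+}\frac hf\,\p_\nu\cG(\cdot,y)\,dS_\g .
\end{equation}

Let $\kappa$ be a compactly supported distribution in $N$ which annihilates all $\phi_h$. By \eqref{eq_poisson}, $\cG\kappa$ has zero Cauchy data on $\Gamma_+$. Unique continuation then gives two facts. The functions $\phi_h$ separate the points of $N$. They are also dense in $C^\infty(\overline B)$ among the functions harmonic near a small ball $\overline B\subset N$.

\subsection{Continuing the isometry}
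Say that $x\in N_1$ is \emph{matched} if some neighborhood of $x$ has an isometric embedding $\Phi$ into $(N_2,\g_2)$ such that $\phi_h^2\circ\Phi=\phi_h^1$ for all $h$. Since the $\phi_h^j$ separate points, $\Phi$ is a well defined injective map on the open set of matched points.

\begin{lem}\label{lem_bdry}
All points of $N_1$ near $\Gamma_+$ are matched. There, $\Phi$ is the identity in the boundary normal coordinates of $\g_1$ and $\g_2$.
\end{lem}

\begin{proof}
By local elliptic regularity, the map from the boundary value of $\phi_h$ to its flux agrees, locally and modulo smoothing operators, with the Dirichlet--to--Neumann map of a compact manifold. Its symbol determines the Taylor series of $\g$ at $\Gamma_+$ in boundary normal coordinates \cite[Proposition 1.3]{LeU}. We can therefore extend both metrics smoothly to a coordinate box $O$ around a point of $\Gamma_+$, so that they agree on the exterior part $E$ of $O$.

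We attach $E$ to both problems, as in \cite{O}. For $\phi\in C_0^\infty(O)$, integration by parts gives
\[
q(u\phi)=\int_{O\cap N}|d\phi|^2_\g\,dV_\g+\int_{O\cap\Gamma}\phi^2\,m,\qquad m=(p-1)f\Lambda^\Gamma_{g,V}f .
\]
On $u^{-1}\cH_0+C_0^\infty(O)$, consider the form
\[
q^e(\phi)=q(u\phi)-\int_{O\cap\Gamma}\phi^2\,m+\int_E|d\phi|_\g^2\,dV_\g .
\]
If $E$ is thin, the middle term is bounded by half of the last one. So $q^e$ is positive and controls the $H^1(O)$ norm. The Riesz representation theorem gives a Green kernel $G^e$ of $\g$ on $O$.

For $\kappa\in C_0^\infty(E)$, the number $-\langle G^e\kappa,\kappa\rangle$ is the infimum of $q^e(\phi)-2\langle\kappa,\phi\rangle$. Minimize first over $u^{-1}\cH_0$. This replaces $q(u\phi)$ by $q(v_h)$, with $h=f\phi|_\Gamma$, and $q(v_h)$ is determined by the flux of $v_h$. Hence $G_1^e=G_2^e$ on $E\times E$.

Theorem \ref{thm_local} gives an isometry equal to the identity on $E$. It preserves normal geodesics, so it is the identity in our coordinates. It preserves the $\phi_h$ by unique continuation.
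\end{proof}

Let $\cW$ be the component of the matched set which is adjacent to $\Gamma_+$. For $y\in\cW$, the function $\cG_1(\cdot,y)-\cG_2(\Phi(\cdot),\Phi(y))$ is harmonic in $\cW$. By \eqref{eq_poisson}, it has zero Cauchy data on $\Gamma_+$. Hence
\begin{equation}\label{eq_green}
\cG_1(x,y)=\cG_2(\Phi(x),\Phi(y)),\qquad x,y\in\cW.
\end{equation}

\begin{lem}\label{lem_cont}
{\rm (a)} Let $x\in\cW$. Suppose that the exponential maps of $\g_1$ at $x$ and of $\g_2$ at $\Phi(x)$ embed the ball of radius $\varepsilon$ into $N_1$ and $N_2$. Then the geodesic ball $B(x,\varepsilon)$ lies in $\cW$, and $\Phi=\exp_{\Phi(x)}\circ\, d\Phi_x\circ\exp_x^{-1}$ there.

{\rm (b)} Suppose that the boundary normal coordinates $(z,z_n)$ of both metrics are defined on $\{0\le z_n\le\varepsilon-|z|^2\}$. Then the interior of this set lies in $\cW$, and $\Phi$ is the identity there in these coordinates.
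\end{lem}

\begin{proof}
In either case, let $\Psi$ be the map in the statement. Let $\varepsilon'\le\varepsilon$ be the largest value for which the claim holds, and suppose that $\varepsilon'<\varepsilon$. By \eqref{eq_green}, Theorem \ref{thm_local} applies to $\g_1$ and $\Psi^*\g_2$ at each interior point of $N_1$ on the boundary of the corresponding set. At points of $\Gamma_+$ we use Lemma \ref{lem_bdry}. The resulting isometries preserve geodesics, so they coincide with $\Psi$. They preserve the $\phi_h$ by unique continuation. This contradicts the choice of $\varepsilon'$.
\end{proof}

For small $t\ge0$, the function $f+th$ is positive exactly on $\Gamma_+$, and the corresponding solutions have no critical points on the boundary. All of the above therefore applies to $f+th$, and gives $\g_j^t$, $\cW^t$, $\Phi^t$. The metrics $\g_j^t$ are differentiable at $t=0$, in $C^\infty$ on compact subsets of $N_j\cup\Gamma_+$.

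Say that $x\in N_1$ is \emph{stably matched} if it has a neighborhood $O$ with the following property. For every $h$, we have $O\subset\cW^t$ for small $t\ge0$, and $\Phi^t|_O$ is differentiable at $t=0$ in $C^\infty(O)$. By Lemma \ref{lem_cont} (b), all points near $\Gamma_+$ are stably matched.

\subsection{Recovering the solution}

\begin{lem}\label{lem_rigid}
On the stably matched set, $d\log u_1=\Phi^*d\log u_2$.
\end{lem}

\begin{proof}
Identify $O$ with its image by $\Phi$, so that $\g_1=\g_2=\g$ and $\phi_h^1=\phi_h^2=\phi_h$. We use $\g$ for scalar products and to identify vectors with covectors. Let
\[
\mathbf n_j=\nabla\log u_j/|\nabla\log u_j|^2,
\]
and let $\pi_j$ be the projection onto $\mathbf n_j^\perp$. Since $\p_t\log u_j=\phi_h$, differentiating \eqref{eq_A} gives
\[
\p_t(\g_j^t)^{-1}|_{t=0}=(p-2)(\pi_j\eta\otimes\mathbf n_j+\mathbf n_j\otimes\pi_j\eta)+(l_j(\eta)+c\,\phi_h)\g^{-1},\qquad\eta=d\phi_h.
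\]
Here $l_j$ is linear, and the constant $c$ does not depend on $j$. Write the difference of the two right hand sides as $\mathcal C(\eta)$. The metrics $\g_1^t$ and $\g_2^t$ are isometric through $\Phi^t$. So $\mathcal C(d\phi_h)=\mathcal L_X\g$ for some vector field $X$.

Let $B\Subset O$ be a small ball, and let $\Rm'$ be the linearization of the curvature tensor at $\g$. Then $\Rm'(\mathcal L_X\g)=\mathcal L_X\Rm$. After subtracting a Killing field from $X$, Korn's inequality gives $\|X\|_{H^1(B)}\le C\|\mathcal L_X\g\|_{L^2(B)}$. Hence
\[
\|\Rm'(\mathcal C(d\phi))\|_{L^2(B)}\le C\|d\phi\|_{L^2(B)}
\]
for $\phi=\phi_h$. By density, this holds for all $\phi$ harmonic near $\overline B$.

The operator on the left has order three. Take $\phi=\cG_1(\cdot,z)$, and let $z$ approach a point $x\in\p B$ from the outside, along the normal. After rescaling, we find that the principal part of the operator at $x$ annihilates the Euclidean fundamental solution away from its pole. So its symbol vanishes at all complex $\zeta$ with $\zeta\cdot\zeta=0$. With $\mathcal C=\mathcal C(\zeta)$, this reads
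\[
\zeta_a\zeta_c\,\mathcal C_{bd}+\zeta_b\zeta_d\,\mathcal C_{ac}-\zeta_a\zeta_d\,\mathcal C_{bc}-\zeta_b\zeta_c\,\mathcal C_{ad}=0.
\]
Contracting with $\zeta^b\zeta^d$ gives $\mathcal C(\zeta)(\zeta,\zeta)=0$. Since $p\ne2$, this means that
\[
|\mathbf n_1|^{-2}(\zeta\cdot\mathbf n_1)^3=|\mathbf n_2|^{-2}(\zeta\cdot\mathbf n_2)^3\quad\text{whenever }\zeta\cdot\zeta=0 .
\]
The null cone is irreducible and spans $\mathbb C^n$, and the $\mathbf n_j$ are real. Hence $\mathbf n_1=\mathbf n_2$ at $x$. Every point of $O$ lies on the boundary of some such ball.
\end{proof}

\subsection{End of the proof}
Let $\cW'$ be the component of the stably matched set which is adjacent to $\Gamma_+$. As $u_1=u_2$ on $\Gamma_+$, Lemma \ref{lem_rigid} gives $u_1=u_2\circ\Phi$ on $\cW'$. So $\Phi$ preserves $A\,dV_g$. The identity
\[
|\nabla u|^{p-2}g^{-1}=A-\frac{p-2}{p-1}\,\frac{A\,du\otimes A\,du}{A(du,du)}
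\]
shows that $\Phi^*g_2=\lambda^2g_1$, with $\lambda^{n-p}=1$. By the equation \eqref{eq_main}, $\Phi$ also preserves $V\,dV_g$. Since either $p\ne n$ or $V_j=1$, we get $\lambda=1$ and $V_2\circ\Phi=V_1$. In particular, $|\nabla u_2|\circ\Phi=|\nabla u_1|$ on $\cW'$.

We claim that $\cW'$ is closed in $N_1$. Let $x_i\in\cW'$ converge to $x\in N_1$. We may assume that $\Phi(x_i)\to y\in M_2$. Then $u_2(y)>0$ and $\nabla u_2(y)\ne0$. If $y\in\p M_2$, then $y\in\Gamma_+$, and $\phi_h^1(x)=h(y)/f(y)$ for all $h$. This contradicts \eqref{eq_poisson}, whose kernel is smooth. Thus $y\in N_2$.

The injectivity radii of $\g_1^t$ near $x$ and of $\g_2^t$ near $y$ are bounded below for small $t$. Lemma \ref{lem_cont} (a), applied at $x_i$ for a large $i$, shows that a ball containing $x$ and $x_i$ is stably matched. This proves the claim.

As $N_1$ is connected, $\cW'=N_1$. Exchanging the two manifolds gives a map $N_2\to N_1$ which preserves the $\phi_h$, and which is therefore the inverse of $\Phi$. This proves Theorem \ref{thm_reg} (i). \qed

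\section{Proofs of Theorem \ref{thm_reg} (ii) and Theorem \ref{thm_main}}\label{sec_main}

Assume that $|\nabla u_j|^{-|p-2|}\in L^1(M_j)$. In particular, $N_j$ has full measure. Let $\mathrm{Lip}_0$ denote the space of Lipschitz functions vanishing on the boundary. We have
\begin{equation}\label{eq_incl}
\mathrm{Lip}_0(M_j)\subset\cH_{0,j}\subset W_0^{1,1}(M_j).
\end{equation}
Indeed, if $p>2$, the first inclusion is part of the definition of $\cH_0$, and the second follows from the Cauchy--Schwarz inequality. If $p<2$, the second is part of the definition, and the first follows from $|\nabla u_j|^{p-2}\in L^1$.

The map $\Phi$ preserves $q$. By \eqref{eq_green}, it also preserves $G$. The functions $G\kappa$, $\kappa\in C_0^\infty(N)$, are dense in $\cH_0$, so $\Phi^*\cH_{0,2}=\cH_{0,1}$.

Let $\zeta\in\mathrm{Lip}_0(M_2)$ be $1$--Lipschitz. By \eqref{eq_incl}, $\zeta\circ\Phi\in W_0^{1,1}(M_1)$, and its gradient has length at most $1$ almost everywhere. So $\zeta\circ\Phi$ is $1$--Lipschitz. The same holds for $\Phi^{-1}$. Taking suprema over $\zeta$, we see that $\Phi$ preserves
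\[
d(x,\p M)\quad\text{and}\quad\min\{d(x,x'),\,d(x,\p M)+d(x',\p M)\}.
\]
Hence $\Phi$ extends to a homeomorphism of the interiors which locally preserves distance. By the Myers--Steenrod theorem, it is a smooth isometry. It preserves the distance to the boundary, so in boundary normal coordinates it extends to a diffeomorphism $M_1\to M_2$. By continuity, $V_2\circ\Phi=V_1$.

By Lemma \ref{lem_bdry}, $\Phi$ is the identity on $\Gamma_+$. Now let $h\in C_0^\infty(\Gamma)$ be arbitrary. The functions $v_h^1$ and $v_h^2\circ\Phi$ solve the same equation in $N_1$ and have the same Cauchy data on $\Gamma_+$. They therefore coincide. Taking boundary traces gives $h=h\circ\Phi$ for all such $h$, so $\Phi|_\Gamma=\mathrm{Id}$. This proves Theorem \ref{thm_reg} (ii).

To prove Theorem \ref{thm_main}, note that if $p=n$ we may replace $(g_j,V_j)$ by $(V_j^{2/n}g_j,1)$. The condition $p>3/2$ is equivalent to $|p-2|<p-1$. By Lemma \ref{lem_crit}, the hypothesis of Theorem \ref{thm_reg} (ii) holds, and the proof is complete. \qed

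\begin{appendix}
\section{The critical set and the linearized problem}\label{app}

The solution $u_f$ is the unique minimizer of $\int(|\nabla u|^p+V|u|^p)\,dV_g$ with boundary value $f$. By \cite{Li}, it is bounded in $C^{1,\alpha}(M)$ when $f$ is bounded in $C^2$. Hence $u_{f+th}\to u_f$ in $C^1(M)$ as $t\to0$. By Schauder theory, the solution is smooth where $u\ne0$ and $\nabla u\ne0$.

Let $f$ be a bump. By the strong maximum principle and Hopf's lemma \cite{PS}, $u>0$ in the interior, and $\p_\nu u\ne0$ at boundary points where $f=0$ or $f=\max f$. At the other boundary points $df\ne0$. Thus $\mathcal Z=\{\nabla u=0\}$ is a compact subset of the interior, and $u\ge C^{-1}d(\cdot,\p M)$.

From now on we only use that $f\ge0$, that $\Gamma_+$ is connected and non-empty, and these properties of $u$. Put $w=|\nabla u|$. The next lemma is a variant of results of \cite{DS}.

\begin{lem}\label{lem_crit}
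The set $N$ is connected, and $V=0$ almost everywhere on $\mathcal Z$. If $V>0$, then $w^{-\theta}\in L^1(M)$ for all $\theta<p-1$.
\end{lem}

\begin{proof}
In $N$, Bochner's formula gives
\begin{align*}
w\dv(A\nabla w)={}&w^{p-2}\big(|\nabla^2u|^2-|\nabla w|^2+(p-2)|\nabla'w|^2+\operatorname{Ric}(\nabla u,\nabla u)\big)\\
&+\nabla(Vu^{p-1})\cdot\nabla u ,
\end{align*}
where $\nabla'$ is the component orthogonal to $\nabla u$. Since $|\nabla^2u|^2-|\nabla w|^2\ge|\nabla'w|^2$, we get $\dv(A\nabla w)\ge-C$ in $N$ near $\mathcal Z$. Test this against $\chi\min((w-\delta)_+,2\varepsilon)$, where $\chi=1$ near $\mathcal Z$, and let $\delta\to0$. For small $\varepsilon$ we obtain
\[
\int_{0<w<2\varepsilon}w^{p-2}|\nabla w|^2\le C\varepsilon .
\]
Let $\eta_\varepsilon=\eta(w/\varepsilon)$, where $\eta$ is a cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Let $m(\varepsilon)$ be the volume of $\{w<\varepsilon\}$. The Cauchy--Schwarz inequality gives
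\begin{equation}\label{eq_cut}
\int w^{p-1}|\nabla\eta_\varepsilon|\le C\varepsilon^{(p-1)/2}m(2\varepsilon)^{1/2}.
\end{equation}

Suppose that a component $N'$ of $M\setminus\mathcal Z$ does not contain $\Gamma_+$. Testing \eqref{eq_main} against $u\eta_\varepsilon1_{N'}$ and using \eqref{eq_cut}, we get $\int_{N'}w^p=0$, which is absurd. So $N$ is connected.

Testing against $1-\eta_\varepsilon$ gives
\[
\int_{w<\varepsilon}Vu^{p-1}\le C\varepsilon^{(p-1)/2}m(2\varepsilon)^{1/2}.
\]
Hence $V=0$ almost everywhere on $\mathcal Z$. If $V>0$, iterating this inequality gives $m(\varepsilon)=O(\varepsilon^\theta)$ for all $\theta<p-1$.
\end{proof}

Let
\[
q(v)=\int_N\big(A\nabla v\cdot\nabla v+(p-1)Vu^{p-2}v^2\big)\,dV_g .
\]
If $p>2$, let $\cH$ be the closure of the Lipschitz functions on $M$ in the norm $(q(v)+\|v\|_{L^2(\p M)}^2)^{1/2}$. If $p<2$, let $\cH$ consist of those $v\in H^1(M)$ for which $q(v)<\infty$ and $\nabla v=0$ almost everywhere on $\mathcal Z$, with the same norm. Note that $u^{p-2}\in L^1(M)$.

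In both cases $\cH$ is a Hilbert space of functions on $N$, and its norm controls the $H^1$ norm on compact subsets of $M\setminus\mathcal Z$. Let $\cH_0$ be the subspace of functions with zero trace. For $\kappa\in C_0^\infty(N)$, define $G\kappa\in\cH_0$ by $q(G\kappa,v)=\int\kappa v\,dV_g$ for all $v\in\cH_0$. This gives a symmetric Green kernel of $L$.

\begin{lem}
Let $h\in C_0^\infty(\Gamma)$. As $t\to0^+$, the quotient $v^t=(u_{f+th}-u_f)/t$ converges in $C^\infty(N\cup\Gamma_+)$ to the minimizer $v_h$ of $q$ among the elements of $\cH$ with trace $h$.
\end{lem}

\begin{proof}
For vectors or scalars $\xi$, $\eta$, put
\[
E_t(\xi,\eta)=\frac2{pt^2}\big(|\xi+t\eta|^p-|\xi|^p-pt|\xi|^{p-2}\xi\cdot\eta\big).
\]
This is comparable to $(|\xi|+t|\eta|)^{p-2}|\eta|^2$. The function $v^t$ minimizes
\[
q_t(v)=\int_M\big(E_t(\nabla u,\nabla v)+VE_t(u,v)\big)\,dV_g
\]
among functions with trace $h$. Let $\psi$ have trace $h$, and let it be Lipschitz if $p>2$, or in $\cH$ if $p<2$. By dominated convergence, $q_t(\psi)\to q(\psi)$. Hence $\limsup q_t(v^t)\le q(v_h)$.

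If $p>2$, it follows that $v^t$ is bounded in $\cH$. If $p<2$, it follows that $v^t$ is bounded in $H^1(M)$. In that case also $\nabla v^t\to0$ in $L^2(\mathcal Z)$, because $t\nabla v^t\to0$ uniformly.

On compact subsets of $N\cup\Gamma_+$, the function $v^t$ solves a uniformly elliptic linear equation whose coefficients converge smoothly to those of $L$. So every sequence $t\to0$ has a subsequence along which $v^t$ converges smoothly there. By Fatou's lemma, the limit $v$ satisfies $q(v)\le q(v_h)$. It lies in $\cH$ and has trace $h$, so $v=v_h$.
\end{proof}
\end{appendix}

\end{document}
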